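\documentclass{amsart}
\usepackage{times,amssymb}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{conjecture}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{example}[prop]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\Prof}{\mathcal{R}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\ent}{\mathfrak{h}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[String hypothesis and rigged configurations]{The string hypothesis and rigged configurations\\ for the Heisenberg chain}
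\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rigged configurations count the eigenstates of the Heisenberg chain under Bethe's string hypothesis, which is known to fail for individual roots. We prove that its macroscopic predictions are correct. Along a subsequence, every sequence of eigenstates has string and hole densities which satisfy the Bethe--Takahashi equations. The Bethe roots condense on the corresponding strings for all eigenstates away from half filling, and for typical eigenstates at every temperature and field. The exponential growth rate of the number of eigenstates with given densities is the entropy of rigged configurations. We also prove the Gaudin--Takahashi formula for the free energy of the ferromagnet and the antiferromagnet at all temperatures.
\end{abstract}

\maketitle

\section{Introduction}

Bethe~\cite{Bethe} described the eigenstates of the Heisenberg chain of length $L$ by sets of complex numbers, now called Bethe roots. He proposed that for large $L$ the roots group into \emph{strings}
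\begin{equation}\label{eq:string}
x+i(k-1),\quad x+i(k-3),\quad\ldots,\quad x-i(k-1)\qquad (x\in\R).
\end{equation}
Under this hypothesis the number of multiplets with $M_k$ strings of length $k$ is
\begin{equation}\label{eq:count}
\prod_{k\ge1}\binom{P_k+M_k}{M_k},\qquad P_k=L-2\sum_{j\ge1}\min(j,k)M_j .
\end{equation}
The objects enumerated by~\eqref{eq:count} are the rigged configurations of Kerov, Kirillov and Reshetikhin~\cite{KKR}. The unrestricted rigged configurations of Takagi~\cite{Takagi} and Schilling~\cite{Schilling} extend this labeling from multiplets to a basis of the whole state space.

The combinatorics of rigged configurations is rigorous. So is the completeness of the Bethe Ansatz, by work of Mukhin, Tarasov and Varchenko~\cite{MTV}. The link between the two is the string hypothesis and, as recalled at the beginning of~\cite{Schilling}, it is not literally true. Strings of length two can collapse to pairs of real roots~\cite{EKS}, and low excitations of the antiferromagnet contain complex roots which belong to no string~\cite{BVV}.

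Nevertheless the thermodynamics of the chain was built on the hypothesis. Following Yang and Yang~\cite{YY}, Takahashi~\cite{Takahashi} and Gaudin~\cite{Gaudin} replaced the sum over eigenstates by a sum over quantum numbers of strings. This leads to
\begin{equation}\label{eq:intro}
\lim_{L\to\infty}\frac1L\log\Tr e^{-\beta\Ham+hZ}
=\max_{\sigma}\bigl(S(\sigma)-\beta e(\sigma)+h\,p_\infty(\sigma)\bigr).
\end{equation}
Here $\sigma$ runs over the macroscopic limits of rigged configurations, and $S$, $e$ and $p_\infty$ are the entropy, energy and magnetization per site (see Section~\ref{sec:profiles}).

For the Bose gas, where all roots are real, the analogue of~\eqref{eq:intro} was proven by Dorlas, Lewis and Pul\'e~\cite{DLP}. For the Heisenberg chain, strings are understood for finitely many roots on the infinite chain~\cite{BT}, and condensation of roots is known for the ground state and certain other states with real roots~\cite{Koz,DKKMT}. A different integral equation for the free energy was established at high temperature by G\"ohmann, Goomanee, Kozlowski and Suzuki~\cite{GGKS}. As far as we know, there has been no proof of a string structure for general eigenstates, of the entropy formula, or of~\eqref{eq:intro} at all temperatures.

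In this paper we supply these proofs. Theorem~\ref{thm:zeros} attaches string and hole densities to an arbitrary sequence of eigenstates, by means of the zeros of the transfer matrix. Theorem~\ref{thm:roots} shows that the Bethe roots condense on these strings. It covers all states away from half filling. At half filling we need a condition on the densities, which holds for the ground state and for thermal states. We expect that it can be dropped (Conjecture~\ref{conj:half}). Theorem~\ref{thm:entropy} counts the eigenstates with any given densities, and Theorem~\ref{thm:TBA} gives~\eqref{eq:intro} for all real $\beta$ and all $h\ge0$.

Our tools are the fusion relations for transfer matrices~\cite{KRS,KR,KNS}. The passage from these relations to integral equations, under assumptions on the location of zeros, is due to Kl\"umper and Pearce~\cite{KP}. It was applied to Suzuki's quantum transfer matrix~\cite{Suzuki} in~\cite{Klumper,KSS}. Ilievski, Medenjak and Prosen~\cite{IMP} found an inversion relation for the fused transfer matrices in the Hilbert--Schmidt norm. Assuming the string hypothesis, these matrices were related to hole densities in~\cite{IQDB}, and the column transfer matrix that we use appears in~\cite{IQ}. Two observations remove the assumptions. First, unitarity of the Lax operator and the maximum principle give an inversion relation in \emph{every} eigenstate. Second, every eigenvalue of the column transfer matrix yields a subsolution of the integral equations, which identifies the dominant one.

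In Section~\ref{sec:setup} we review the transfer matrices, define the limits of rigged configurations and collect some potential theory. Section~\ref{sec:strings} treats the string structure of eigenstates. The entropy and the free energy are computed in Section~\ref{sec:counting}.

\section{The Heisenberg chain}\label{sec:setup}

Section~\ref{sec:transfer} recalls the transfer matrices and Bethe roots, Section~\ref{sec:profiles} introduces profiles, and Section~\ref{sec:potential} lists the facts on subharmonic functions that we need. Throughout we write $f^{[k]}(u)=f(u+ik)$ and $f^\pm=f^{[\pm1]}$, and $\St$ is the strip $|\im u|<1$.

\subsection{Transfer matrices}\label{sec:transfer}

Let $V_j$ be the irreducible unitary $\mathfrak{su}(2)$-module of dimension $j+1$. Let $X^+,X^-,Z$ be the standard generators of $\mathfrak{sl}_2$, so that $Z$ has eigenvalues $j,j-2,\ldots,-j$ on $V_j$. The Hermitian operator
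\[
\Omega=Z\otimes Z+2X^+\otimes X^-+2X^-\otimes X^+
\]
on $V_j\otimes V_1$ acts by $j$ on $V_{j+1}$ and by $-j-2$ on $V_{j-1}$. The \textbf{transfer matrices} on $V_1^{\otimes L}$ are
\[
T_j(u)=\Tr_{V_j}(u+i\Omega_1)\cdots(u+i\Omega_L).
\]
They commute with each other and with $\mathfrak{sl}_2$. The leading term of $T_j$ is $(j+1)u^L$, and $T_0=u^L$. Since $V_j$ is isomorphic to its complex conjugate, $T_j(x)$ is Hermitian for real $x$. The Hamiltonian $\Ham=2iT_1'(i)T_1(i)^{-1}$ is the sum of the $L$ transpositions of cyclically adjacent sites. For $j\ge1$ the fusion relations~\cite{KRS,KR,KNS} read
\begin{align}
T_j^+T_j^-&=T_{j-1}T_{j+1}+T_0^{[j+1]}T_0^{[-j-1]},\label{eq:hirota}\\
T_1^{[j+1]}T_j&=T_0^{[j]}T_{j+1}^++T_0^{[j+2]}T_{j-1}^-.\label{eq:fusion}
\end{align}

\begin{theorem}\cite{MTV}
For $0\le M\le L/2$, the operator $T_1(u)$ has simple spectrum on the highest weight vectors of weight $L-2M$. For each eigenvalue there is a unique monic polynomial $Q$ of degree $M$ such that
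\begin{equation}\label{eq:TQ}
T_1Q=T_0^+Q^{[-2]}+T_0^-Q^{[2]}.
\end{equation}
\end{theorem}

We call these eigenlines $\xi$ \textbf{states}, so that each state generates one multiplet. When a state is fixed, $T_j$ and $\Ham$ denote its eigenvalues. The polynomials $T_j$ and $Q$ are real. The zeros of $Q$ are the \textbf{Bethe roots}. Set
\[
\nu_\xi=\frac1L\sum_{T_1(w)=0}\delta_w,\qquad \mu_\xi=\frac1L\sum_{Q(w)=0}\delta_w .
\]

\subsection{Profiles of rigged configurations}\label{sec:profiles}

A rigged configuration of type $A_1$ consists of numbers $M_k$ with all $P_k\ge0$ and, for each $k$, a partition in an $M_k\times P_k$ box. Such a partition is an arrangement of $M_k$ strings and $P_k$ holes on a line. The next definition is the usual continuum version of these data~\cite{Takahashi}. Put
\[
s(x)=\frac1{4\cosh(\pi x/2)},\qquad \int_\R s=\frac12 .
\]
The Fourier transform of $s$ is $1/(2\cosh\omega)$, which has no zeros.

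\begin{definition}
Let $\sigma_0=\delta_0$. A \textbf{profile} is a sequence $\sigma=(\sigma_j)_{j\ge1}$ of nonnegative measures on $\R$ of mass at most $1$, such that the measures $\rho_j$ defined by the \textbf{Bethe--Takahashi equations}
\begin{equation}\label{eq:BT}
\rho_j+\sigma_j=s*(\sigma_{j-1}+\sigma_{j+1})\qquad(j\ge1)
\end{equation}
are nonnegative. The set of profiles, with the product of the vague topologies, is denoted by $\Prof$.
\end{definition}

By~\eqref{eq:BT} these measures have bounded densities, the \textbf{string density} $\rho_j$ and the \textbf{hole density} $\sigma_j$. Let $m_j=\int\rho_j$, $p_j=\int\sigma_j$, $m=\sum_jjm_j$ and $p_\infty=1-2m$. The \textbf{depth} $n=n(\sigma)$ is the least $j$ with $\sigma_j=0$, or $\infty$ if there is none. The energy and the entropy are
\[
e(\sigma)=1-2\log2+4\pi\int s\,\sigma_1,\qquad
S(\sigma)=\sum_{j\ge1}\int\ent(\rho_j,\sigma_j),
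\]
where $\ent(a,b)=(a+b)\log(a+b)-a\log a-b\log b$. Note that
\begin{equation}\label{eq:young}
\ent(a,b)=\inf_{\eta>0}\bigl((a+b)\log(1+\eta)-b\log\eta\bigr),
\end{equation}
and that the infimum is attained at $\eta=b/a$ if $a,b>0$.

A profile determines two measures on $\C$. The measure $\mu_\sigma$ is obtained by placing a string~\eqref{eq:string} at $x$ with density $\rho_k(x)$, for all $k$. Its mass is $m$. The measure $\nu_\sigma$ has density $\sigma_1$ on $\R$ and density $\rho_k$ on each of the lines $\im u=\pm(k+1)$.

We often use the following \textbf{convexity principle}: a bounded sequence $(d_j)_{j\ge0}$ with $2d_j\le d_{j-1}+d_{j+1}$ for all $j\ge1$ is weakly decreasing.

\begin{lemma}\label{lem:profiles}\mbox{}
\begin{enumerate}
\item Every profile satisfies $p_j=1-2\sum_k\min(j,k)m_k$. In particular $m\le\frac12$, the $p_j$ decrease to $p_\infty$, $j(p_j-p_{j+1})\to0$, and $\nu_\sigma$ has mass $1$.
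\item For measurable functions $\vartheta_j:\R\to[0,1]$ there is exactly one profile with $\sigma_j=\vartheta_j\cdot(\rho_j+\sigma_j)$ for all $j\ge1$.
\item The set $\Prof$ is compact and convex, and $\sigma\mapsto\nu_\sigma$ is continuous and injective. The functions $S$ and $p_\infty$ are bounded and upper semicontinuous, $p_\infty$ is affine, and $S$ is strictly concave.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrating~\eqref{eq:BT} gives $2m_j=p_{j-1}-2p_j+p_{j+1}$. Since $p_0=1$ and the $p_j$ lie in $[0,1]$, this implies (1).

For (2), iterate the monotone map $\sigma_j\mapsto\vartheta_j\cdot s*(\sigma_{j-1}+\sigma_{j+1})$ starting from $0$. The masses stay at most $1$, so the iteration converges to a solution. Uniqueness follows from the convexity principle for the $L^1$-distances between two solutions.

The functions $a_j(x)=j/\pi(x^2+j^2)$, with $a_0=\delta_0$, satisfy $a_j=s*(a_{j-1}+a_{j+1})$. The convexity principle for the masses of $(\sigma_j-a_j)_+$ gives $\sigma_j\le a_j$. Hence vague and weak convergence agree on $\Prof$. Compactness, continuity and the claims on $p_\infty=\inf p_j$ follow. The measure $\nu_\sigma$ determines $\sigma_1$ and all $\rho_j$, and hence $\sigma$ by~\eqref{eq:BT}.

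By~\eqref{eq:young}, each term of $S$ is an infimum of continuous functions of $\sigma$, indexed by the bounded continuous functions $\log\eta$ on $\R$. The choice $\eta=j^2$ bounds the $j$-th term by $2j^{-2}+2m_j\log j$. Thus the series converges uniformly, and $S$ is bounded and upper semicontinuous. The function $\ent$ is concave, and it is affine only along rays from the origin. So if $S$ is affine on a segment, its endpoints satisfy the condition in (2) with the same $\vartheta_j$, and they coincide.
\end{proof}

\begin{example}
The profile $\sigma_j=a_j$ has no strings, and $e=1$. It describes the ferromagnetic vacuum. The profile $\sigma_j=0$ has depth $1$, $\rho_1=s$ and $e=1-2\log2$. It describes the antiferromagnetic ground state.
\end{example}

\subsection{Subharmonic functions}\label{sec:potential}

We refer to~\cite{Ransford} and~\cite[Theorem 4.1.9]{Hormander} for the following facts. A sequence of subharmonic functions $v_L$ on a domain, which is locally bounded above and does not tend to $-\infty$ locally uniformly, has a subsequence converging in $L^1_{\mathrm{loc}}$ to a subharmonic function $v$. The Riesz measures $\Delta v_L/2\pi$ then converge vaguely, and $\limsup\max_Cv_L\le\max_Cv$ for compact $C$ (Hartogs' lemma). The value of a subharmonic function at a point equals its essential upper limit there, and also its upper limit along any segment ending there.

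For a nonzero polynomial $\tau$, Poisson's formula in $\St$ gives
\begin{equation}\label{eq:poisson}
\log|\tau|\le s*\log|\tau^+\tau^-|\quad\text{on }\R .
\end{equation}
Equality holds everywhere if $\tau$ has no zeros in $\St$, and nowhere otherwise. Similarly, $v=s*(v^++v^-)$ on $\R$ for a function $v$ of polynomial growth which is harmonic on $\overline\St$.

The Green function of $\St$ with pole $0$ is $G(u)=\log|\coth(\pi u/4)|$. It satisfies $G^++G^-=0$ and, uniformly in $x\in\R$,
\begin{equation}\label{eq:normal}
G(x+i(1-t))=2\pi t\,s(x)+O(t^2).
\end{equation}
Given finite measures $\sigma_j$ on $\R$, we set
\[
w_j(u)=\int G(u-x)\,d\sigma_j(x)\qquad(|\im u|<2).
\]
Let $\overline w_j$ equal $w_j$ on $\St$ and $0$ elsewhere. If $\sigma_j\neq0$, then $w_j>0$ on $\St$. By~\eqref{eq:normal}, $\Delta\overline w_j/2\pi$ equals $-\sigma_j$ on $\R$ and $s*\sigma_j$ on each of the lines $\im u=\pm1$.

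Finally define
\begin{gather*}
K(u)=\log\left|\frac{2\,\Gamma(\frac34+\frac u{4i})}{\Gamma(\frac14+\frac u{4i})}\right|,\qquad E=K^{[2]}+K^{[-2]},\\
H_j(u)=K(i(j+1)+u)+K(i(j+1)-u).
\end{gather*}
Then $H_j$ is harmonic for $|\im u|<j+2$, and $E$ is harmonic for $\im u>1$. By Stirling's formula, $E(u)=\log|u|+O(|u|^{-2})$ for $\im u\ge2$. The relations $K^++K^-=\log|u|$ and $K(-\bar u)=K(u)$ and the reflection formula for $\Gamma$ give
\begin{gather}
H_j(x\pm i)=\log|x+i(j+1)|,\qquad H_j^++H_j^-=\log|u^2+(j+1)^2|,\label{eq:H}\\
\log|u+ij|+H_{j+1}^+=\log|u+i(j+2)|+H_{j-1}^-=E^{[j+1]}+H_j,\label{eq:HE}\\
H_0=\log|u|+G,\qquad H_1=E+G^-,\qquad E+E^{[2]}=\log|(u-i)(u+3i)|.\label{eq:E}
\end{gather}

\section{String structure of eigenstates}\label{sec:strings}

In Section~\ref{sec:inversion} we prove a bound which holds in every state. From it we derive the limiting distribution of the zeros of $T_1$ in Section~\ref{sec:zeros}, and that of the Bethe roots in Section~\ref{sec:roots}.

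\subsection{A uniform inversion relation}\label{sec:inversion}

For $j\ge1$ set $Y_j=T_{j-1}T_{j+1}/(u^2+(j+1)^2)^L$. Then~\eqref{eq:hirota} becomes
\begin{equation}\label{eq:inversion}
T_j^+T_j^-=(u^2+(j+1)^2)^L\,(1+Y_j).
\end{equation}

\begin{lemma}\label{lem:unitary}
In every state
\begin{equation}\label{eq:norm}
|T_j(u)|\le(j+1)\max\bigl(|u+ij|,|u-i(j+2)|\bigr)^L\qquad(u\in\C),
\end{equation}
and $|Y_j|\le j(j+2)$ on $\St$.
\end{lemma}

\begin{proof}
The operator $u+i\Omega$ is normal with eigenvalues $u+ij$ and $u-i(j+2)$. This gives~\eqref{eq:norm}. On the line $\im u=1$ the two eigenvalues have the same modulus, so that $|T_j(x\pm i)|\le(j+1)|x+i(j+1)|^L$. At $x\pm i$ the denominator of $Y_j$ has modulus $|x+ij|^L|x+i(j+2)|^L$. Hence $|Y_j|\le j(j+2)$ on the boundary of $\St$. Since $Y_j$ is holomorphic and bounded on $\overline\St$, the maximum principle applies.
\end{proof}

\begin{example}
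The function $Y_1$ vanishes to order $L$ at $0$, so that $|Y_1(u)|\le3|\tanh(\pi u/4)|^L$ on $\St$. For the singlet at $L=2$ we have $Q=u$, $T_1=2u^2+6$ and $Y_1=3u^2(u^2+8)/(u^2+4)^2$.
\end{example}

\subsection{Zeros of the transfer matrix}\label{sec:zeros}

The next theorem shows that the Bethe--Takahashi equations hold for arbitrary states.

\begin{theorem}\label{thm:zeros}
Every sequence of states with $L\to\infty$ has a subsequence along which $\nu_\xi\to\nu_\sigma$ weakly for some profile $\sigma$. Whenever $\nu_\xi\to\nu_\sigma$, the following hold.
\begin{enumerate}
\item The functions $L^{-1}\log|T_1|$ converge in $L^1_{\mathrm{loc}}$ to a function $\psi_1$, which equals $H_1-w_1$ for $|\im u|<2$ and satisfies
\begin{equation}\label{eq:psi}
\psi_1=E+\sum_{j\ge0}\overline w_j^{[-j-1]}\qquad\text{for }\im u>1.
\end{equation}
\item For $j\ge1$ and $0<|\im u|<2$ we have $\limsup L^{-1}\log|T_j(u)|\le H_j(u)-w_j(u)$. If $j\le n(\sigma)$, the limit exists and equality holds.
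\item The energy per site $\Ham/L$ tends to $e(\sigma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\sigma\mapsto\nu_\sigma$ is injective, it suffices to find a subsequence and a profile with all the stated properties.

By Jensen's formula the mean of $L^{-1}\log|T_j|$ over $|u|=r$ is at least $\log r$. In view of~\eqref{eq:norm} we may therefore assume that $L^{-1}\log|T_j|\to\psi_j$ in $L^1_{\mathrm{loc}}$ and almost everywhere, for all $j$. Here $\psi_j$ is subharmonic, $\psi_j(\bar u)=\psi_j(u)$, and
\begin{equation}\label{eq:bounds}
\psi_j(u)\le\log\max\bigl(|u+ij|,|u-i(j+2)|\bigr),\qquad
\frac1{2\pi}\int_0^{2\pi}\psi_j(re^{i\theta})\,d\theta\ge\log r .
\end{equation}
In particular the Riesz measure $\nu_j$ of $\psi_j$ has mass $1$, and $\nu_\xi\to\nu_1$ weakly. Let $n\le\infty$ be the least $j$ with $\nu_j(\R)=0$. Let $\sigma_j$ be the restriction of $\nu_j$ to $\R$ for $j<n$, and set $\sigma_j=0$ for $j\ge n$. Note that $\sigma_0=\delta_0$.

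We first claim that
\begin{equation}\label{eq:strip}
\psi_j=H_j-w_j\qquad\text{for }|\im u|<2\text{ and }0\le j\le n.
\end{equation}
For $j=0$ this is in~\eqref{eq:E}. Let $1\le j\le n$. By Lemma~\ref{lem:unitary}, the limit $\psi_{j-1}+\psi_{j+1}-\log|u^2+(j+1)^2|$ of $L^{-1}\log|Y_j|$ is a nonpositive subharmonic function on $\St$. It is not harmonic, because $\sigma_{j-1}\ne0$. Hence it is strictly negative, and Hartogs' lemma shows that $Y_j\to0$ locally uniformly on $\St$.

By~\eqref{eq:inversion}, a compact subset of $0<|\im u|<2$ therefore contains no zero of $T_j$ for large $L$. On this region $\psi_j$ is harmonic, and the convergence to $\psi_j$ is locally uniform together with derivatives. Moreover $\psi_j(x\pm i)=\log|x+i(j+1)|$. Thus $\psi_j+w_j-H_j$ is harmonic for $|\im u|<2$ and vanishes on $\partial\St$. By~\eqref{eq:bounds} the integral of $|\psi_j|$ over $|u|<r$ grows polynomially in $r$. So this harmonic function has polynomial growth in $\St$, and it vanishes by the Phragm\'en--Lindel\"of principle. This proves~\eqref{eq:strip}, and (2) for $j\le n$. Since $\Ham=2\partial_y\log|T_1(iy)|$ at $y=1$, and $2\partial_yH_1(iy)=1-2\log2$ there, (3) follows from~\eqref{eq:normal}.

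Next we prove~\eqref{eq:psi}. For $1<\im u<2$ it follows from~\eqref{eq:strip} and~\eqref{eq:E}. Let $1\le j<n$ and $0<\im u<1$. By~\eqref{eq:strip} and~\eqref{eq:HE}, the two terms on the right of~\eqref{eq:fusion} have the exponential growth rates
\[
E^{[j+1]}+H_j+w_{j+1}^-\qquad\text{and}\qquad E^{[j+1]}+H_j-w_{j-1}^- .
\]
The first is strictly larger. Hence $\psi_1^{[j+1]}=E^{[j+1]}+w_j+w_{j+1}^-$. This is~\eqref{eq:psi} almost everywhere in $1<\im u<n+1$.

If $n$ is finite, we still need to show that $\psi_1=E$ for $\im u>n+1$. Taking limits along vertical segments from below, we find $\psi_1=E$ on the line $\im u=n+1$. Above this line $\psi_1-E$ is subharmonic and bounded above, hence nonpositive. Suppose that it is not identically zero. Then it is negative, and comparison with the Green function of the half-plane gives $\psi_1-E\le-c(\im u-n-1)/|u|^2$ for large $|u|$, with $c>0$. The points with $|\im u|\le n+1$ make up a fraction $O(1/r)$ of the circle $|u|=r$, and there $\psi_1\le\log(r+3)$. Hence the mean of $\psi_1$ over this circle is at most $\log r-c'/r+O(r^{-2})$ with $c'>0$. This contradicts~\eqref{eq:bounds}.

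By~\eqref{eq:strip} and~\eqref{eq:psi}, $\nu_1$ consists of $\sigma_1$ on $\R$ and of $s*(\sigma_{j-1}+\sigma_{j+1})-\sigma_j$ on the lines $\im u=\pm(j+1)$. Since $\nu_1\ge0$, the sequence $\sigma$ is a profile of depth $n$, and $\nu_1=\nu_\sigma$. The densities are bounded, so both sides of~\eqref{eq:psi} are continuous and agree everywhere.

It remains to prove (2) beyond the depth. By~\eqref{eq:bounds}, \eqref{eq:H} and the maximum principle, $\psi_j\le H_j$ on $\overline\St$ for all $j$. For $j\ge n$ and $0<\im u<1$ we have $\psi_1^{[j+1]}=E^{[j+1]}$. Then~\eqref{eq:fusion} and~\eqref{eq:HE} give $\psi_{j+1}^+\le H_{j+1}^+$. Hence $\psi_{j+1}\le H_{j+1}$ for $|\im u|<2$, and Hartogs' lemma applies.
\end{proof}

\subsection{Bethe roots}\label{sec:roots}

Let $\nu_\xi\to\nu_\sigma$. Define the \textbf{potential} of a finite measure $\mu$ on $\C$ as
\[
\int\log\frac{|u-w|}{\max(1,|w|)}\,d\mu(w).
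\]
It is at most $\mu(\C)\log(1+|u|)$. Let $\vp_0$ be the potential of $\mu_\sigma$, and set
\[
\la=\log\left|\frac{u+i}{u-i}\right|+\vp_0^{[-2]}-\vp_0^{[2]}.
\]

\begin{lemma}\label{lem:lambda}
For $\im u>0$ we have $\psi_1=\log|u+i|+\vp_0^{[-2]}-\vp_0$. The function $\la$ is continuous for $\im u>1$, positive for $0<\im u<n+1$, and zero for $\im u\ge n+1$.
\end{lemma}

\begin{proof}
On $\im u>1$ the subharmonic function $\psi_1-\log|u+i|$ is nonpositive and has boundary value $0$. By the second inequality in~\eqref{eq:bounds}, its Riesz decomposition has no linear term. It is therefore the Green potential
\[
\sum_k\int\log\left|\frac{u-x-i(k+1)}{u-x+i(k-1)}\right|\rho_k(x)\,dx ,
\]
which telescopes from $\vp_0^{[-2]}-\vp_0$. Both sides are harmonic for $0<\im u<2$, so the identity extends to $\im u>0$.

It follows that $\la=\psi_1+\psi_1^{[2]}-\log|(u-i)(u+3i)|$. By Theorem~\ref{thm:zeros} and~\eqref{eq:E}, this equals $w_0^-+w_2^-$ for $0<\im u\le1$, and $\sum_{j\ge0}\bigl(\overline w_j^{[-j-1]}+\overline w_j^{[-j+1]}\bigr)$ for $\im u>1$.
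\end{proof}

We can now prove the string hypothesis. Roots may escape to infinity, so the natural notion of convergence is vague convergence.

\begin{theorem}\label{thm:roots}
Let $\nu_\xi\to\nu_\sigma$. Every vague limit point of the measures $\mu_\xi$ has mass $m$. Moreover $\mu_\xi\to\mu_\sigma$ vaguely in each of the following cases:
\begin{enumerate}
\item[(a)] $m<\frac12$, which is automatic if $\limsup M/L<\frac12$;
\item[(b)] only finitely many $\rho_k$ are nonzero;
\item[(c)] infinitely many $\rho_k$ have support $\R$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mu$ be a limit point, so that $\mu(\C)\le\frac12$. Let $\vp$ be its potential and $g=\vp-\vp_0$. Along a subsequence the potentials of $\mu_\xi$ converge to $\vp$ in $L^1_{\mathrm{loc}}$ and almost everywhere. No term of~\eqref{eq:TQ} can be exponentially larger than both others. By Lemma~\ref{lem:lambda} this means that for almost all $u$ with $\im u>0$,
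\begin{equation}\label{eq:trop}
\text{the largest of }\ g^{[-2]},\quad g,\quad g^{[2]}-\la\ \text{ occurs at least twice.}
\end{equation}
Let $\Bad$ be the set of $u$ with $\im u>0$ and $g(u-2i)\ne g(u)$. If $\Bad$ is a null set, the finite signed measure $\mu-\mu_\sigma$ is $2i$-periodic on $\im u>-2$. It then vanishes there, and by symmetry $\mu=\mu_\sigma$.

The functions
\begin{align*}
\kappa&=\vp_0+\vp_0^{[-2]}-\log|u-i|,\\
W&=\max(g^{[-2]},g)+\kappa=\max\bigl(\vp^{[-2]}+\vp_0,\ \vp+\vp_0^{[-2]}\bigr)-\log|u-i|
\end{align*}
are subharmonic for $\im u>1$ and bounded above for $\im u\ge2$. We have $\kappa=\kappa^{[2]}+\la$. Recall that a subharmonic function on $\C$ which is bounded above is constant.

First assume that $n$ is finite. For $\im u>n+1$ we have $\la=0$, so that $\kappa$ and, by~\eqref{eq:trop}, $W$ are $2i$-periodic there. Their periodic extensions to $\C$ are constant. Hence $\max(g^{[-2]},g)$ is constant for $\im u>n+1$. Since $\rho_k=0$ for $k>n$, the function $g$ is subharmonic on $\im u>n-1$. It attains its maximum there, so it is constant on this half-plane. For $0<\im u<n+1$ we have $\la>0$, and so $g^{[2]}=g$ implies $g^{[-2]}=g$ by~\eqref{eq:trop}. Moving downwards we find that $\Bad$ is null.

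From now on assume that $n=\infty$ and that $\Bad$ is not null. We show that $\mu(\C)=m=\frac12$ and that (c) fails. This suffices, because (b) and $m=\frac12$ imply $n<\infty$ by Lemma~\ref{lem:profiles}.

Almost everywhere on $\Bad$, condition~\eqref{eq:trop} gives $g^{[2]}=\max(g^{[-2]},g)+\la$. Thus $u+2i\in\Bad$ and $W^{[2]}=W$. Almost everywhere off $\Bad$ it gives $W-\la\le W^{[2]}\le W$, with $W^{[2]}=W-\la$ unless $u+2i\in\Bad$. So the functions $W^{[2r]}$ decrease as $r\to\infty$, and their limit is a constant $c$. We have $W=c$ almost everywhere on $\Bad\cap\{\im u>1\}$, so $c$ is finite. Altogether
\begin{equation}\label{eq:W}
W^{[2]}=\max(W-\la,\,c)\qquad\text{for }\im u>1.
\end{equation}
This holds at first almost everywhere, and then everywhere by taking essential upper limits. Since $c\le W\le(\mu(\C)+m-1)\log|u|+O(1)$, we obtain $\mu(\C)=m=\frac12$.

Suppose now that (c) holds. Then the support of $\mu_\sigma$ contains all lines $\im u=k$ with $k$ of one fixed parity. Call these the full lines. Put $\La=\sum_{r\ge0}\la^{[2r]}$ and $U=W-\La$. Iterating~\eqref{eq:W} gives $U\le c$.

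We claim that $U=c$ on the full lines. If $U(u_0)<c$, then by~\eqref{eq:W} and upper semicontinuity there are $r$ and a neighborhood $O$ of $u_0+2ir$ with $W=W^{[2]}=c$ on $O$. There $g+\kappa^{[2]}\le W-\la<c$. So the other term in the maximum defining $W^{[2]}$ equals $c$, that is, $\vp^{[2]}+\vp_0=\log|u+i|+c$ on $O$. Hence $\mu_\sigma(O)=0$, and $u_0$ is not on a full line.

In particular $\La$ is finite on the full lines. The functions $\kappa^{[2r]}$ therefore decrease to a finite constant, and $\La$ differs from $\kappa$ by this constant. Being subharmonic and lower semicontinuous, $\La$ is continuous. It is harmonic off the lines $\im u\in\Z$, so $U$ is subharmonic off these lines.

Since $U<c$ almost everywhere on $\Bad\cap\{\im u>2\}$, we have $U<c$ throughout some strip $k<\im u<k+1$ with $k\ge2$. One edge of this strip is a full line; let $I$ be a segment on it. By Hopf's lemma there is $a>0$ such that $U\le c-at$ at the points of the strip near $I$ which have distance $t$ from the edge. By~\eqref{eq:W}, $W^{[2r]}=\max(U+\La^{[2r]},c)$. Apply the submean inequality for this function to a circle of small radius $t$ around $x\in I$. Since $\La>0$ is continuous, we find that the mean of $\La^{[2r]}$ over the circle exceeds $\La^{[2r]}(x)$ by at least $at/\pi$. For almost all $x$ this excess is $(2b+o(1))t$, where $b$ is the linear density of the Riesz measure of $\kappa$ at $x+2ir$. Thus $b\ge a/2\pi$ almost everywhere on $I+2ir$, for every $r$. This is impossible since $\mu_\sigma$ is finite.
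\end{proof}

\section{Counting eigenstates}\label{sec:counting}

In Section~\ref{sec:column} we compute the growth rate of traces of products of transfer matrices. We invert this result in Section~\ref{sec:entropy} to count states. Section~\ref{sec:TBA} treats the free energy and thermal states.

\subsection{The column transfer matrix}\label{sec:column}

\begin{definition}
A \textbf{row set} is a finite multiset of pairs $(k_a,u_a)$ with $k_a\ge1$ and $0<|\im u_a|<2$, which is invariant under complex conjugation of the $u_a$. For a state $\xi$ and a profile $\sigma$ set
\[
\Pi_\xi=\prod_aT_{k_a}(u_a)\ge0,\qquad\Phi(\sigma)=\sum_a\bigl(H_{k_a}(u_a)-w_{k_a}(u_a)\bigr).
\]
\end{definition}

Fix a row set and $h>0$. Let $R_{j,k}(v)$ be the operator on $V_j\otimes V_k$ which acts on the summand $V_{j+k-2r}$ by $\prod_{0\le l<\min(j,k)}(v-i\pm i(j+k-2l))$, with the lower sign exactly for $l<r$. Thus $R_{j,1}=v+i\Omega$. The \textbf{column transfer matrices} on $\bigotimes_aV_{k_a}$ are
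\[
\tau_j(v)=\Tr_{V_j}\Bigl(e^{hZ}\prod_aR_{j,k_a}(v+u_a)\Bigr),
\]
where $Z$ acts on $V_j$. Exchanging the order of the traces gives
\begin{equation}\label{eq:rotate}
\Tr_{V_1^{\otimes L}}\Bigl(e^{hZ}\prod_aT_{k_a}(u_a)\Bigr)=\Tr\tau_1(0)^L .
\end{equation}

We use the following standard consequences of fusion~\cite{KRS,KR,KNS}. For $j\ge k$, the operator $R_{j,k}(v)$ is the restriction to $V_k\subset V_1^{\otimes k}$ of a product of the $k$ operators $R_{j,1}(v+i(k-1-2l))$, $0\le l<k$. The $\tau_j(v)$ commute and preserve weights. They satisfy $\tau_0=1$ and
\begin{equation}\label{eq:Tsystem}
\tau_j^+\tau_j^-=c_j\,\tau_{j-1}\tau_{j+1}+f_j\qquad(j\ge1),
\end{equation}
where
\[
c_j=\prod_{a:\,k_a=j}(v+u_a),\qquad
f_j=\prod_a\ \prod_{0\le l<\min(j,k_a)}\bigl((v+u_a)^2+(j+k_a-2l)^2\bigr).
\]
Both $c_j$ and $f_j$ are positive on $\R$. The polynomial $\tau_j$ has even degree and a positive scalar leading coefficient. By an \textbf{eigenvalue} we mean a joint eigenvalue $(\tau_j)_{j\ge0}$ on some weight space.

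Put $z=e^{-2h}$ and $d=\sum_ak_a$. The operator $e^{-hj}\tau_j$ is a polynomial in $z$, so it is also defined at $z=0$.

\begin{lemma}\label{lem:large}
An eigenvalue of weight $d-2b$ satisfies
\[
e^{-hj}\tau_j(v)=\frac{(v+ij)^{d-b}(v-ij)^b}{1-z}\bigl(1+O(j^{-1/2})\bigr)\qquad(j\to\infty),
\]
uniformly for $v\in\overline\St$ and for $z$ in compact subsets of $[0,1)$.
\end{lemma}

\begin{proof}
Write each $R_{j,k_a}$ as a product of operators $R_{j,1}$. The weight vector of $V_j$ which is $r$ steps below the top contributes to $e^{-hj}\tau_j$ with the factor $z^r$. Within $d$ steps of this vector we have $Z=j+O(r+1)$ and $X^\pm=O(\sqrt{j(r+1)})$ on $V_j$. So each of the $d$ factors equals $v+ijZ$, acting on its copy of $V_1$, up to an error $O((r+1)\sqrt j)$. Now sum over $r$. The main term is scalar on the weight space, so the estimate passes from operators to eigenvalues.
\end{proof}

\begin{lemma}\label{lem:positive}
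For every $h>0$ there is an eigenvalue for which all $\tau_j$ are positive on $\R$ and have no zeros in $\overline\St$.
\end{lemma}

\begin{proof}
Call an eigenvalue of weight $0$ good if, for all $j$, $\tau_j$ has no zeros in $\overline\St$ and has positive real part on $\R$. We first show that a good eigenvalue is positive on $\R$. Let $\theta_j$ be the branch of $\arg\tau_j$ on $\overline\St$ which vanishes at infinity, so that $|\theta_j|<\pi/2$ on $\R$. By~\eqref{eq:Tsystem}, $\theta_j^++\theta_j^-$ is the principal argument of $f_j+c_j\tau_{j-1}\tau_{j+1}$ on $\R$. Its modulus is at most $|\theta_{j-1}+\theta_{j+1}|$. Since $\theta_j=s*(\theta_j^++\theta_j^-)$ and $\theta_0=0$, the convexity principle for $\sup_\R|\theta_j|$ gives $\theta_j=0$ on $\R$.

Let $A$ be the set of $z\in[0,1)$ for which a good eigenvalue exists. At $z=0$ the operator $e^{-h}\tau_1$ is the upper left entry of a product of $2\times2$ matrices. It is triangular in the lexicographically ordered weight basis, with diagonal part $\prod_a(v+u_a+iZ_a)$. Choose $Z_a=\pm k_a$ according to the sign of $\im u_a$. Then~\eqref{eq:Tsystem} gives
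\[
e^{-hj}\tau_j=\prod_a\ \prod_{0\le l<\min(j,k_a)}\bigl(v+u_a\pm i(j+k_a-1-2l)\bigr),
\]
which is good. Hence $0\in A$.

The eigenvalues depend continuously on $z$. For each $j$ the conditions on $\tau_j$ are open, and by Lemma~\ref{lem:large} they hold for all large $j$, locally uniformly in $z$. So $A$ is open. Finally consider a limit of good eigenvalues at some $z\in(0,1)$. Its polynomials $\tau_j$ are nonnegative on $\R$, and they have no zeros in $\St$ by Hurwitz's theorem. By~\eqref{eq:Tsystem}, $|\tau_j(x\pm i)|^2\ge f_j(x)>0$. So the limit is good, and $A=[0,1)$.
\end{proof}

\begin{prop}\label{prop:trace}
For every row set and every $h\ge0$,
\[
\lim_{L\to\infty}\frac1L\log\Tr\Bigl(e^{hZ}\prod_aT_{k_a}(u_a)\Bigr)=\max_\Prof\,(S+hp_\infty+\Phi).
\]
\end{prop}

\begin{proof}
Before the limit is taken, both sides are $1$-Lipschitz in $h$. So we may assume $h>0$. For an eigenvalue $(\tau_j)$ define bounded functions on $\R$ by
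\[
\eta_j=\frac{c_j|\tau_{j-1}\tau_{j+1}|}{f_j},\qquad\ell_j=\log(1+\eta_j),\qquad
\gamma_j(x)=-\sum_{a:\,k_a=j}G(x+u_a),
\]
and set $\ell_0=0$. From~\eqref{eq:poisson} and~\eqref{eq:Tsystem} we obtain
\begin{equation}\label{eq:sub}
\log|\tau_j|\le s*\log|\tau_j^+\tau_j^-|\le s*\log f_j+s*\ell_j .
\end{equation}
One checks factor by factor that $(c_j/f_j)^+(c_j/f_j)^-=1/(f_{j-1}f_{j+1})$, and that the function $\log|c_j/f_j|+\sum_{k_a=j}G(v+u_a)$ is harmonic on $\overline\St$. Since $G^++G^-=0$, Poisson's formula gives $\log(c_j/f_j)=\gamma_j-s*\log(f_{j-1}f_{j+1})$. Hence
\begin{equation}\label{eq:subTBA}
\log\eta_j\le\gamma_j+s*(\ell_{j-1}+\ell_{j+1}).
\end{equation}
For the eigenvalue of Lemma~\ref{lem:positive}, \eqref{eq:sub} and~\eqref{eq:subTBA} are equalities.

Let $\sigma$ be any profile. By~\eqref{eq:BT},
\begin{multline}\label{eq:parts}
\sum_{j=1}^J\int\Bigl((\rho_j+\sigma_j)\ell_j-\sigma_j\cdot s*(\ell_{j-1}+\ell_{j+1})\Bigr)\\
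=\int s\,\ell_1+\int\sigma_{J+1}\cdot s*\ell_J-\int\sigma_J\cdot s*\ell_{J+1}.
\end{multline}
By Lemma~\ref{lem:large}, $\ell_J=2hJ-2\log(1-z)+o(1)$ uniformly on $\R$. Together with Lemma~\ref{lem:profiles}(1), this shows that~\eqref{eq:parts} tends to $\int s\,\ell_1-hp_\infty$ as $J\to\infty$.

Set $\Psi=\max_\Prof\bigl(S+hp_\infty+\sum_j\int\gamma_j\sigma_j\bigr)$. For an arbitrary eigenvalue, take the profile of Lemma~\ref{lem:profiles}(2) with $\vartheta_j=\eta_j/(1+\eta_j)$. The infimum in~\eqref{eq:young} is then attained at $\eta_j$. So by~\eqref{eq:subTBA}, the $j$-th summand in~\eqref{eq:parts} is at most $\int(\ent(\rho_j,\sigma_j)+\gamma_j\sigma_j)$, and $\int s\,\ell_1\le\Psi$. For the eigenvalue of Lemma~\ref{lem:positive}, \eqref{eq:young} gives the opposite bound on the summands for every profile. Therefore
\begin{equation}\label{eq:value}
\int s\,\ell_1\le\Psi,\qquad\text{with equality for the eigenvalue of Lemma~\ref{lem:positive}.}
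\end{equation}

By~\eqref{eq:H}, $\int s\log f_1=\sum_aH_{k_a}(u_a)$. The reflection $x\mapsto-x$ preserves $\Prof$, $S$ and $p_\infty$, so that $\Psi+\sum_aH_{k_a}(u_a)=\max(S+hp_\infty+\Phi)$. By~\eqref{eq:sub} and~\eqref{eq:value}, this number is the largest value of $\log|\tau_1(0)|$.

Consider any eigenvalue which attains it. Both inequalities in~\eqref{eq:sub} are then equalities for $j=1$ at $0$. So $\tau_1$ has no zeros in $\St$, and $\tau_1^+\tau_1^->0$ on $\R$. Poisson's formula for $\arg\tau_1$ gives $\tau_1(0)>0$. The terms of largest modulus in~\eqref{eq:rotate} thus do not cancel, and the proposition follows.
\end{proof}

\subsection{Entropy}\label{sec:entropy}

Fix a metric for weak convergence of probability measures on $\C$. We identify states and profiles with their measures $\nu_\xi$ and $\nu_\sigma$. Let $N_L(\sigma,\ve)$ be the number of states in the open ball of radius $\ve$ around $\sigma$.

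For $n\le\infty$ let $\Lin_n$ be the space of functions on $\Prof$ spanned by the constants and the integrals $\int f\sigma_k$, where $k\le n$ and $f\in C_0(\R)$.

\begin{lemma}\label{lem:dense}
Every element of $\Lin_n$ is a uniform limit of functions $\Phi+\mathrm{const}$ belonging to row sets with all $k_a\le n$.
\end{lemma}

\begin{proof}
Let $x,b\in\R$. By~\eqref{eq:normal}, $N$ copies of the two pairs $(k,x\pm i(1-b/N))$ contribute $\mathrm{const}-4\pi b\,(s*\sigma_k)(x)+O(1/N)$ to $\Phi$. The translates of $s$ span a dense subspace of $C_0(\R)$, because the Fourier transform of $s$ has no zeros.
\end{proof}

\begin{theorem}\label{thm:entropy}
For every profile $\sigma$,
\[
\lim_{\ve\to0}\liminf_{L\to\infty}\frac1L\log N_L(\sigma,\ve)
=\lim_{\ve\to0}\limsup_{L\to\infty}\frac1L\log N_L(\sigma,\ve)=S(\sigma).
\]
In particular every profile is a limit of states.
\end{theorem}

\begin{proof}
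A multiplet has dimension at most $L+1$. So Proposition~\ref{prop:trace} gives
\begin{equation}\label{eq:pressure}
\frac1L\log\sum_\xi\Pi_\xi\to\max(S+\Phi).
\end{equation}
By Theorem~\ref{thm:zeros}(2), given $\sigma$ and $\delta>0$, all states in a small ball around $\sigma$ satisfy $L^{-1}\log\Pi_\xi\le\Phi(\sigma)+\delta$ for large $L$. If all $k_a\le n(\sigma)$, they also satisfy $L^{-1}\log\Pi_\xi\ge\Phi(\sigma)-\delta$.

We start with the upper bound. Let $n=n(\sigma)$. By~\eqref{eq:pressure} and Lemma~\ref{lem:dense}, the upper limit in the theorem is at most
\[
\inf_{F\in\Lin_n}\ \max_{\sigma'\in\Prof}\bigl(S(\sigma')+F(\sigma')-F(\sigma)\bigr).
\]
The function in brackets is linear in $F$, and it is concave and upper semicontinuous on the compact convex set $\Prof$. So the minimax theorem~\cite{Fan} allows us to exchange $\inf$ and $\max$. The infimum over $F$ is $-\infty$ unless $\sigma'_k=\sigma_k$ for all $k\le n$. This forces $\sigma'=\sigma$, since the masses $p_k$ decrease. Hence the expression equals $S(\sigma)$.

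For the lower bound fix $\ve>0$ and $0<\delta<1$. By strict concavity, $(\sigma,S(\sigma))$ is an extreme point of the compact convex set $\{(\sigma',t)\mid-1\le t\le S(\sigma')\}$. By Choquet's lemma~\cite[Proposition 25.13]{Choquet}, the open half-spaces containing an extreme point cut out a basis of its neighborhoods. If such a half-space omits $(\sigma,-1)$, it has the form $t+F(\sigma')>0$ with $F\in\Lin_\infty$. Approximating $F$ by Lemma~\ref{lem:dense}, we obtain a row set and $0<\delta'<\delta$ with the following property. Every $\sigma'$ with $(S+\Phi)(\sigma')\ge\max(S+\Phi)-3\delta'$ lies in the $\ve$-ball around $\sigma$ and satisfies $S(\sigma')>S(\sigma)-\delta$.

Around each $\sigma'\in\Prof$ choose a ball which, for large $L$, contains at most $e^{L(S(\sigma')+\delta')}$ states, all with $\Pi_\xi\le e^{L(\Phi(\sigma')+\delta')}$. If $\sigma'$ lies in the $\ve$-ball around $\sigma$, choose its ball inside that one. Finitely many of these balls cover $\Prof$. By Theorem~\ref{thm:zeros} they contain all states for large $L$. By~\eqref{eq:pressure}, one of them, with center $\sigma'$ say, contains at least $e^{L(\max(S+\Phi)-\Phi(\sigma')-2\delta')}$ states. Comparing the two counts gives $(S+\Phi)(\sigma')\ge\max(S+\Phi)-3\delta'$. Hence $N_L(\sigma,\ve)\ge e^{L(S(\sigma')-2\delta')}\ge e^{L(S(\sigma)-3\delta)}$.
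\end{proof}

The next corollary recovers the growth rate of the number~\eqref{eq:count} of rigged configurations.

\begin{corollary}
Let $m_k\ge0$ with $\sum_kkm_k\le\frac12$, and set $p_j=1-2\sum_k\min(j,k)m_k$. Among the profiles with these masses, the largest growth rate in Theorem~\ref{thm:entropy} is $\sum_k\ent(m_k,p_k)$.
\end{corollary}

\begin{proof}
Since $\ent$ is concave and homogeneous, $S\le\sum_k\ent(m_k,p_k)$. Consider the profile with constant $\vartheta_k=p_k/(p_k+m_k)$, where $0/0=0$. It has the given masses by the convexity principle, and it attains the bound.
\end{proof}

\subsection{Free energy}\label{sec:TBA}

For $\beta\in\R$ and $h>0$ the \textbf{Gaudin--Takahashi equations} are
\begin{equation}\label{eq:TBA}
\log\eta_j=-4\pi\beta\,\delta_{j,1}\,s+s*\log\bigl((1+\eta_{j-1})(1+\eta_{j+1})\bigr)\qquad(j\ge1).
\end{equation}
Here $\eta_0=0$, each $\log\eta_j$ is a bounded function on $\R$, and $j^{-1}\log\eta_j\to2h$ uniformly. The case $\beta>0$ is the antiferromagnet and $\beta<0$ is the ferromagnet.

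\begin{theorem}\label{thm:TBA}
Equation~\eqref{eq:intro} holds for all $\beta\in\R$ and $h\ge0$. For $h>0$ the equations~\eqref{eq:TBA} have a solution, and for every solution both sides of~\eqref{eq:intro} equal
\[
-\beta(1-2\log2)+\int s\,\log(1+\eta_1).
\]
\end{theorem}

\begin{proof}
Take the row set consisting of $N$ copies of the pairs $(1,\pm i(1-\beta/N))$. By~\eqref{eq:normal}, $\ve_N=\sup_\R|\gamma_1+4\pi\beta s|$ tends to $0$. Since every profile has depth at least $1$, Theorem~\ref{thm:zeros} shows that, uniformly over all states,
\[
\Bigl|\frac1L\log\Pi_\xi-\sum_aH_1(u_a)+\beta\Bigl(\frac\Ham L-1+2\log2\Bigr)\Bigr|\le\ve_N+o(1)\qquad(L\to\infty).
\]
Proposition~\ref{prop:trace} now yields~\eqref{eq:intro} as $N\to\infty$.

For $a>0$ the constants $\eta_j=\sinh^2((j+a)h)/\sinh^2h-1$, $j\ge1$, solve~\eqref{eq:TBA} with $-4\pi\beta s$ replaced by $\log(\sinh ah/\sinh h)$. They form a subsolution for small $a$ and a supersolution for large $a$. Monotone iteration produces a solution in between.

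Let $\eta$ be any solution. Let $\eta'$ belong to the eigenvalue of Lemma~\ref{lem:positive} for the above row set and a field $h'>h$. Put $d_0=2\ve_N$ and $d_j=\sup_\R(\log\eta_j-\log\eta_j')_+$. The function $\log(1+e^x)$ is increasing and $1$-Lipschitz, so $2d_j\le d_{j-1}+d_{j+1}$. Moreover $d_j=0$ for large $j$. Hence $d_1\le2\ve_N$, and by~\eqref{eq:value}
\[
\int s\log(1+\eta_1)\le\max_\Prof\Bigl(S+h'p_\infty+\int\gamma_1\sigma_1\Bigr)+\ve_N .
\]
Let $N\to\infty$ and $h'\to h$. The opposite inequality follows in the same way with $0<h'<h$.
\end{proof}

The \textbf{Gibbs measure} gives each state a probability proportional to the trace of $e^{-\beta\Ham+hZ}$ over its multiplet.

\begin{corollary}\label{cor:typical}
Let $\beta\in\R$ and $h\ge0$. The maximum in~\eqref{eq:intro} is attained at a unique profile $\sigma$, and all its densities $\rho_k$ are positive almost everywhere. Under the Gibbs measure, the Bethe root distribution $\mu_\xi$ converges vaguely in probability to the string distribution $\mu_\sigma$.
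\end{corollary}

\begin{proof}
Uniqueness follows from strict concavity. Let $\sigma^\circ$ be the profile with all $\vartheta_j=\frac12$, whose densities are everywhere positive. Along the segment $(1-t)\sigma+t\sigma^\circ$, consider the amount by which $\ent(\rho_k,\sigma_k)$ exceeds its linear interpolation. It is nonnegative, and after division by $t$ it tends to $\infty$ as $t\to0$ wherever exactly one of $\rho_k,\sigma_k$ vanishes. By Fatou's lemma and maximality, this happens only on a null set. Since $\rho_k+\sigma_k>0$ whenever $\sigma_{k-1}\ne0$, induction shows that all densities are positive almost everywhere.

By Theorem~\ref{thm:roots}, states converging to a profile $\sigma'$ satisfy $\limsup(L-2M)/L\le p_\infty(\sigma')$. So by Theorems~\ref{thm:zeros} and~\ref{thm:entropy}, a small ball around $\sigma'$ contributes at most $\exp L((S-\beta e+hp_\infty)(\sigma')+\delta)$ to the trace. By compactness and~\eqref{eq:intro}, the states outside any ball around $\sigma$ have exponentially small probability. Now apply Theorem~\ref{thm:roots}(c).
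\end{proof}

Our argument does not determine the Bethe roots when $m=\frac12$, strings of unbounded length occur, and all but finitely many $\rho_k$ vanish on some interval. Theorems~\ref{thm:zeros} and~\ref{thm:entropy} do cover these profiles.

\begin{conjecture}\label{conj:half}
The convergence $\mu_\xi\to\mu_\sigma$ of Theorem~\ref{thm:roots} holds for every profile.
\end{conjecture}

It would also be interesting to treat the rigged configurations of types $ADE$ in~\cite{Schilling}. There the analogues of $Y_j$ have poles in the strip, coming from the neighboring Dynkin nodes, so that Lemma~\ref{lem:unitary} needs a replacement.

\end{document}
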